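\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\art}{art}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

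\title[$\delta$-regularity in positive characteristic]{Wild cameral covers and the $\delta$-regularity of the Hitchin system in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hitchin fibration is $\delta$-regular in characteristic $p\geq 5$, for $\GL_n$ of any rank and for every reductive group for which $p$ is very good. The theorem includes the classical Hitchin system, where the twisting line bundle is canonical. It also includes primes dividing the order of the Weyl group, where cameral covers can be wildly ramified. As a consequence, a family of integral separable spectral curves of geometric genus $\gamma$ in the cotangent bundle of a curve has dimension at most $\gamma$. The proof combines the residue theorem with a bound for the number of parameters of a local torsor in terms of its Artin conductor.
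\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent In his proof of the fundamental lemma \cite{Ngo10}, Ng\^o attached to each point $a$ of the Hitchin base a commutative group $\mathcal{P}_a$ acting on the Hitchin fibre over $a$. The dimension of the affine part of this group is denoted by $\delta(a)$. The fibration is called \emph{$\delta$-regular} if
\[ \codim\{a:\delta(a)\geq j\}\geq j\quad\text{for all } j. \]
This inequality is the numerical hypothesis of Ng\^o's support theorem. In characteristic zero it follows from symplectic geometry \cite{Ngo11}. That argument rests on generic smoothness, and it breaks down in characteristic $p$: every fibre of the function $y^2-x^p$ on the symplectic plane is a singular curve. In this paper we prove $\delta$-regularity in characteristic $p\geq5$, under hypotheses on $p$ which do not depend on the curve, the line bundle or $\delta$.

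\subsection{$\delta$-regularity}
Let $k$ be an algebraically closed field of characteristic $p$ and let $C$ be a smooth connected projective curve of genus $g$ over $k$. Let $G$ be a connected reductive group over $k$ with Weyl group $W$, and let $L$ be a line bundle on $C$ of degree $d>0$. We assume the following throughout.
\begin{itemize}
\item We have $p\geq5$, and either $G=\GL_n$ or $p$ is very good for $G$.
\item Either $L$ is the canonical bundle $\omega$, or $d>2g-2$.
\end{itemize}
A prime $p\geq 5$ is very good unless $G$ has a factor of type $A_{n-1}$ with $p\mid n$, or $p=5$ and $G$ has a factor of type $E_8$. Let $\cA$ be the Hitchin base, and let $\cA^\heartsuit\subset\cA$ be the open subset over which the cameral cover is generically a $W$-torsor. These objects and the function $\delta$ are defined in Section~\ref{sec:cameral}.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
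Let $Z\subset\cA^\heartsuit$ be an irreducible closed subset with geometric generic point $a$. Then
\[ \codim Z\geq\delta(a). \]
\end{thm}

\noindent In positive characteristic, Ng\^o proved this inequality when $p\nmid\#W$ and $d$ is sufficiently large in terms of $\delta$ \cite[\S5.7]{Ngo10}. He deduced it from the local codimension formula of Goresky, Kottwitz and MacPherson \cite{GKM}, using the large degree to make the conditions at different points of $C$ independent. For $L=\omega$ the degree cannot be increased, and for $p\mid\#W$ the local formula is not available. Theorem~\ref{thm:intro} covers both of these situations. We do not treat the characteristics $2$ and $3$, and Section~\ref{sec:examples} shows where our argument fails there.

\subsection{The Severi inequality for spectral curves}
For $G=\GL_n$, the points of $\cA$ correspond to spectral curves of degree $n$ over $C$ in the total space of $L$. In this case the theorem bounds the dimension of a family of curves in terms of their geometric genus.

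\begin{cor}[Corollary \ref{cor:severi}]
Let $p\geq5$ and $n\geq1$. Let $Z\subset\cA$ be an irreducible subvariety whose geometric generic member is integral, generically \'etale over $C$, and of geometric genus $\gamma$. Then
\[ \dim Z\leq\begin{cases}\gamma & \text{if } L=\omega,\\ \gamma-1+n(d-2g+2) & \text{if } d>2g-2.\end{cases} \]
\end{cor}

\noindent Generic \'etaleness is automatic when $p\nmid n$, and it cannot be omitted when $n=p$. In characteristic zero such bounds come from the deformation theory of plane curve singularities; see \cite{DH}, and \cite{dC} for their role in support theorems. There one shows that tangent vectors to $Z$ are regular on the normalisation of the curve. In characteristic $p$ they can have poles. Tyomkin \cite{Tyo} overcame this difficulty for toric surfaces by tropical methods.

Our approach is to allow the poles. We make the tangent space of $Z$ isotropic for a residue pairing, which we choose so that the poles at simple branch points contribute non-degenerately. The use of the residue theorem to produce isotropic subspaces is familiar from Mumford's work on theta characteristics \cite{Mum}. Residues at the ramification points of a cameral cover also appear in the formula for the Donagi--Markman cubic \cite{Bal}.

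\subsection{Wild ramification}
Each of the remaining branch points is handled by counting the parameters on which the cover depends near that point. A tame local cover has no parameters other than the position of the branch point, whereas a wild one can have arbitrarily many. We show that the Artin conductor controls them.

\begin{prop}[Propositions \ref{prop:descent} and \ref{prop:conductor}]
Let $\Omega\supset k$ be algebraically closed, and let $\rho$ be a continuous representation of the absolute Galois group of $\Omega((X))$ on $\QQ^r$ with finite image $I$. Suppose that $I$ is neither trivial nor generated by a single reflection. Then $\rho$ is defined over $\Omega_0((X))$ for an algebraically closed field $k\subset\Omega_0\subset\Omega$ with
\[ 1+\trdeg(\Omega_0/k)\leq\tfrac12\art(\rho). \]
\end{prop}

\noindent The parameters are counted one ramification jump at a time. For $I=\ZZ/p^s\ZZ\rtimes\ZZ/m\ZZ$, this count is due to Pries \cite{Pri} when $s=1$ and to Obus and Pries \cite{OP} in general. Comparing such a count with a conductor is a technique from the wild McKay correspondence \cite{Yas}. The inequality above has the same shape as the criterion for canonical singularities of Tavernier and Yasuda \cite[\S6]{TY}, with half the Artin conductor in place of the $\mathbf v$-function. These two functions agree for permutation representations \cite[Thm.~4.8]{WY}.

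\subsection{Structure}
Section~\ref{sec:cameral} recalls cameral covers and expresses $\delta$ in terms of Artin conductors. Section~\ref{sec:torsors} bounds the field of definition of a local torsor. In Section~\ref{sec:derivatives} we differentiate the tautological section of the cameral cover along $Z$ and study the poles of the result. Section~\ref{sec:estimate} contains the proof of the main theorem, followed by examples.

\subsection{Notation}
We fix a maximal torus of $G$, with cocharacter lattice $\Lambda$ of rank $r$, Lie algebra $\ft=\Lambda\otimes k$ and set of roots $\Phi$. For a subgroup $H\subset W$ we write $r_H=\dim_\QQ(\Lambda\otimes\QQ)^H$. The letter $\Omega$ always denotes an algebraically closed extension of $k$. We write $\Gamma_\Omega$ for the absolute Galois group of $\Omega((X))$, and we use the upper numbering for ramification groups. If $\rho\colon\Gamma_\Omega\to\GL(\Lambda\otimes\QQ)$ has finite image $I$, its Artin conductor is
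\begin{equation}\label{eq:art}
\art(\rho)=\codim(\Lambda\otimes\QQ)^{I}+\int_0^\infty\codim(\Lambda\otimes\QQ)^{I^w}\,dw.
\end{equation}
This is an integer by Artin's theorem \cite[Ch.~VI, \S2]{Ser}.

\section{Cameral covers}\label{sec:cameral}

\subsection{The reflection representation}
The hypothesis on $G$ is used only through the following standard facts.

\begin{lem}\label{lem:weyl}
The representation $\ft$ of $W$ has the following properties.
\begin{enumerate}
\item It carries a non-degenerate invariant symmetric bilinear form $\langle\,,\rangle$.
\item We have $k[\ft]^W=k[f_1,\dots,f_r]$, with $f_i$ homogeneous of degree $e_i$. The degrees satisfy $\sum_i(e_i-1)=\#\Phi/2$, and exactly $r_W$ of them equal $1$.
\item For every subgroup $H\subset W$ we have $\dim_k\ft^H\leq r_H$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\GL_n$ the representation is the permutation representation of $S_n$, and all three statements are clear. Suppose that $p$ is very good. Then $p$ is prime to the index of connection, so $\Lambda^W\oplus\ZZ\Phi^\vee$ has index prime to $p$ in $\Lambda$. The lattice $\ZZ\Phi^\vee$ has an invariant integral form whose discriminant is the index of connection up to powers of $2$ and $3$. This gives (1).

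A very good prime is not a torsion prime for $G$. By Demazure's theorem \cite{Dem}, the ring $k[\ft]^W$ is therefore polynomial with the same degrees as in characteristic zero. This gives (2).

For (3), we use Steinberg's theorem that, when $p$ is not a torsion prime, the stabiliser in $W$ of any element of $\ft$ is generated by reflections \cite[\S3]{Ste}. Let $\Phi'$ be the set of roots whose differentials vanish on $\ft^H$. Applying the theorem to a general element of $\ft^H$ shows that $H\subset W(\Phi')$. Since $p$ is very good, $\Lambda^\vee/\ZZ\Phi'$ has no $p$-torsion \cite[I, \S4]{SS}. Hence
\[ \dim\ft^H\leq r-\operatorname{rank}\Phi'=r_{W(\Phi')}\leq r_H.\qedhere \]
\end{proof}

\subsection{The function $\delta$}
The Hitchin base is the affine space $\cA=\bigoplus_iH^0(C,L^{e_i})$. Note that $g\geq2$ when $L=\omega$, because $d>0$. By Riemann--Roch,
\begin{equation}\label{eq:dimA}
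\dim\cA=\frac{d\,\#\Phi}{2}+r(d-g+1)+\begin{cases}r_W&\text{if }L=\omega,\\0&\text{if }d>2g-2.\end{cases}
\end{equation}

The \emph{cameral cover} of $a=(a_i)\in\cA(\Omega)$ is the finite cover of $C_\Omega$ cut out in the total space of $\ft\otimes L$ by the equations $f_i(y)=a_i$. The point $a$ lies in $\cA^\heartsuit$ if this cover is a $W$-torsor over the generic point of $C_\Omega$. In this case, let $\pi\colon Y\to C_\Omega$ be the normalisation of one of its irreducible components. This is a Galois cover whose group is a subgroup $H=H_a$ of $W$. It comes with a \emph{tautological section}
\[ y\in H^0(Y,\ft\otimes\pi^*L)^H, \]
whose generic value has trivial stabiliser in $W$. For each $c\in C(\Omega)$, a choice of local parameter and of a point of $Y$ above $c$ gives a local monodromy representation $\rho_c\colon\Gamma_\Omega\to H$. We write $\art_c$ for its Artin conductor on $\Lambda\otimes\QQ$.

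\begin{defi}
The \emph{Prym variety} $\Prym_a$ is the reduced identity component of $(\Jac(Y)\otimes\Lambda)^H$. We set
\[ \delta(a)=\frac{d\,\#\Phi}{2}+r(g-1)+r_W-\dim\Prym_a. \]
\end{defi}

\noindent In the setting of \cite[\S\S4.8, 4.9, 4.13]{Ngo10}, the first three terms give the dimension of the group of isomorphism classes of $\mathcal P_a$, and $\Prym_a$ is isogenous to its abelian part. Thus $\delta(a)$ is the dimension of the affine part. For $\GL_n$ this can be seen directly for every $p$. The first three terms give the arithmetic genus of the spectral curve $S_a$, and $\Prym_a$ is isogenous to the Jacobian of its normalisation. So $\delta(a)$ is the dimension of the affine part of $\Pic^0(S_a)$.

\begin{lem}\label{lem:delta}
For $a\in\cA^\heartsuit(\Omega)$ we have
\[ \dim\Prym_a=r(g-1)+r_H+\frac12\sum_c\art_c,\qquad \delta(a)=\frac{d\,\#\Phi}{2}-\frac12\sum_c\art_c+r_W-r_H. \]
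\end{lem}

\begin{proof}
Let $\ell\neq p$ be a prime. By Weil's formula \cite[Ch.~VI, \S4]{Ser}, the virtual representation $\sum_i(-1)^iH^i(Y,\QQ_\ell)$ of $H$ is $2-2g$ times the regular representation, minus the sum of the Artin representations at the branch points. Tensoring with $\Lambda$ and taking invariants gives
\[ 2r_H-2\dim\Prym_a=r(2-2g)-\sum_c\art_c. \]
Both formulas follow.
\end{proof}

\section{Fields of definition of local torsors}\label{sec:torsors}

\subsection{Counting parameters}
Let $k\subset\Omega_0\subset\Omega$ be algebraically closed fields. Every finite separable extension of $\Omega_0((X))$ is given by an Eisenstein polynomial, so it is linearly disjoint from $\Omega((X))$. The restriction map $\Gamma_\Omega\to\Gamma_{\Omega_0}$ is therefore surjective.

\begin{defi}
Let $\rho\colon\Gamma_\Omega\to I$ be a continuous surjection onto a finite group. We say that $\rho$ \emph{descends to} $\Omega_0$ if it factors through $\Gamma_{\Omega_0}$. We write $I^{>j}=\bigcup_{w>j}I^w$ and set
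\[ \mu(\rho)=\sum_{j\in\ZZ_{\geq0}}\log_p\#I^{>j}. \]
\end{defi}

\begin{prop}\label{prop:descent}
The homomorphism $\rho$ descends to an algebraically closed field $\Omega_0$ with $\trdeg(\Omega_0/k)\leq\mu(\rho)$.
\end{prop}

\begin{proof}
We use induction on the order of the wild inertia group $P=I^{>0}$. If $P$ is trivial, then $\rho$ is given by a Kummer extension and descends to $k$.

Otherwise, let $u>0$ be the last upper ramification jump, and let $M$ be a minimal non-trivial normal subgroup of $I$ contained in $I^u$. Then $M$ is an elementary abelian $p$-group, of order $p^f$ say, and it is central in $P$. Let $\bar\rho$ be the composite $\Gamma_\Omega\to I/M$. The upper numbering is compatible with quotients, so
\[ \mu(\rho)=\mu(\bar\rho)+f\lceil u\rceil. \]
By induction, $\bar\rho$ descends to an algebraically closed field $\Omega_1$ with $\trdeg(\Omega_1/k)\leq\mu(\bar\rho)$. The group $\Gamma_{\Omega_1}$ has $p$-cohomological dimension at most $1$, so $\bar\rho$ has a lift $\rho_1\colon\Gamma_{\Omega_1}\to I$. We can then write $\rho=z\rho_1$ for a cocycle $z\colon\Gamma_\Omega\to M$.

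We next describe $H^1(\Gamma_\Omega,M)$. Let $m=\#(I/P)$ and $s=X^{1/m}$. The action on $M$ factors through $I/P$, the Galois group of $\Omega((s))/\Omega((X))$. As $m$ is prime to $p$, Artin--Schreier theory over $\Omega((s))$ gives
\[ H^1(\Gamma_\Omega,M)=\bigoplus_{j>0,\ p\nmid j}N_j\otimes_k\Omega,\qquad N_j=(ks^{-j}\otimes_{\FF_p}M)^{I/P}. \]
The dimensions of any $m$ consecutive spaces $N_j$ add up to $f$. Moreover, if a class vanishes on $\Gamma_\Omega^w$ for all $w>u$, then its components with $j>mu$ are zero. Let $(z_j)$ be the components of the class of $z$.

We claim that $z_j\in N_j\otimes\Omega_1$ for $j>mu$. Let $\sigma\in\Aut(\Omega/\Omega_1)$, acting on $\Omega((X))$ through the coefficients. By linear disjointness, we can extend $\sigma$ to the separable closure so that it fixes the separable closure of $\Omega_1((X))$. Conjugation by $\sigma$ then preserves the ramification filtration of $\Gamma_\Omega$ and leaves $\rho_1$ unchanged. Hence $\rho^\sigma=z^\sigma\rho_1$ is trivial on $\Gamma_\Omega^w$ for $w>u$, as is $\rho$. It follows that $z^\sigma-z$ vanishes on these groups, and so $\sigma(z_j)=z_j$ for $j>mu$. The fixed field of $\Aut(\Omega/\Omega_1)$ is $\Omega_1$, which proves the claim.

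The components $z_j$ with $j\leq mu$ have at most $f\lceil u\rceil$ coordinates in total. Let $\Omega_0$ be the algebraic closure of the field they generate over $\Omega_1$. Then the class of $z$ comes from $\Gamma_{\Omega_0}$. Coboundaries also factor through $\Gamma_{\Omega_0}$, so $\rho$ descends to $\Omega_0$.
\end{proof}

\subsection{Comparison with the Artin conductor}
The next estimate depends on the representation being defined over $\QQ$.

\begin{prop}\label{prop:conductor}
Let $\rho\colon\Gamma_\Omega\to\GL(\Lambda\otimes\QQ)$ have finite image $I$. If $I$ is neither trivial nor generated by a single reflection, then
\[ 1+\mu(\rho)\leq\tfrac12\art(\rho). \]
\end{prop}

\begin{proof}
For $w\geq0$, let $b(w)$ be the codimension of $(\Lambda\otimes\QQ)^{I^w}$. This function is non-increasing. If $b(0)=1$, then $I$ acts faithfully on a rational line and is generated by a reflection. Hence $b(0)\geq2$. If $\rho$ is tame, then $\mu(\rho)=0$ and $\art(\rho)=b(0)$, and we are done.

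Suppose that $\rho$ is wild. Minkowski's bound \cite[Thm.~1]{Ser07} states that a finite $p$-subgroup $Q\subset\GL_b(\QQ)$ satisfies
\[ \log_p\#Q\leq\sum_{i\geq0}\left\lfloor\frac{b}{p^i(p-1)}\right\rfloor\leq\frac{p}{(p-1)^2}\,b\leq\frac5{16}\,b. \]
The $p$-group $I^{>j}$ acts faithfully on a complement of its invariants, which has dimension at most $b(j)$. We also have $b(j)\leq\int_{j-1}^jb(w)\,dw$ for $j\geq1$. By \eqref{eq:art},
\[ \mu(\rho)\leq\frac5{16}\sum_{j\geq0}b(j)\leq\frac5{16}\art(\rho). \]
This proves the proposition when $\art(\rho)\geq6$. Since $I$ contains an element of order $p$, we have $\art(\rho)>b(0)\geq p-1\geq4$. The only remaining case is $\art(\rho)=5$. There the integer $\mu(\rho)$ is at most $1$, and the inequality holds again.
\end{proof}

\section{Derivatives of the tautological section}\label{sec:derivatives}

\subsection{Construction}
Let $Z\subset\cA^\heartsuit$ be an integral closed subscheme with function field $K$. From now on, $\Omega$ is an algebraic closure of $K$ and $a\in\cA^\heartsuit(\Omega)$ is the geometric generic point of $Z$. We keep the notation $Y$, $H$ and $y$ of Section~\ref{sec:cameral}. Since $k$ is perfect, the $\Omega$-vector space
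\[ \cD=\Der_k(K,\Omega) \]
has dimension $\dim Z$.

Let $F$ be the function field of $C_K$, so that $F\subset\Omega(C)\subset\Omega(Y)$. Choose a basis of $\ft$ and a non-zero rational section $e$ of $L$, both defined over $k$. The cameral cover is defined over $K$ and is generically \'etale. Hence the coordinates of $y$ are elements of $\Omega(Y)$ which are separable algebraic over $F$.

Each $v\in\cD$ extends uniquely to a derivation $F\to\Omega(C)$ vanishing on $k(C)$. It then extends uniquely to the separable closure of $F$ in $\Omega(Y)$, with values in $\Omega(Y)$.

\begin{defi}
We denote by $\nu(v)$ the rational section of $\ft\otimes\pi^*L$ obtained by applying $v$ to the coordinates of $y$.
\end{defi}

\noindent This does not depend on $e$ or on the basis, because $v$ vanishes on $k(C)$.

\begin{lem}\label{lem:nu}
The map $v\mapsto\nu(v)$ is $\Omega$-linear and injective, and each $\nu(v)$ is $H$-invariant.
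\end{lem}

\begin{proof}
Linearity and invariance follow from the uniqueness of the extension of $v$. Write $a_i=\sum_ja_{ij}b_{ij}$, where the $b_{ij}$ form a $k$-basis of $H^0(C,L^{e_i})$. The elements $a_{ij}$ generate $K$ over $k$. If $\nu(v)=0$, then differentiating $f_i(y)=a_i$ gives $\sum_jv(a_{ij})b_{ij}=0$. Thus $v(a_{ij})=0$ for all $i$ and $j$, and $v=0$.
\end{proof}

\noindent We say that $\nu(v)$ is \emph{regular at} $c\in C(\Omega)$ if it is regular at a point of $Y$ above $c$. By invariance, it is then regular at all such points. The pairing $\langle\nu(v),\nu(v')\rangle$ is a rational section of $L^2$ on $C_\Omega$. It is regular wherever $\nu(v)$ and $\nu(v')$ both are.

\subsection{Unramified points and reflection points}
Fix $c\in C(\Omega)$. Choose an affine open $U\subset C$ with $c\in U(\Omega)$, an \'etale coordinate $x\in\mathcal O(U)$, and a generator $e$ of $L|_U$. We use $e$ to trivialise $L$. Put $x_0=x(c)$ and $X=x-x_0$, so that the completed local ring of $C_\Omega$ at $c$ is $\Omega[[X]]$. We expand functions on $Y$ at a chosen point above $c$.

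Let $K^s$ be the separable closure of $K$ in $\Omega$. Let $R\subset\Omega[[X]]$ be the henselisation of the local ring of $C_{K^s}$ at the closed point below $c$. If $q\geq1$ is the least power of $p$ with $x_0^q\in K^s$, then $R$ is a discrete valuation ring with uniformiser
\[ \varpi=x^q-x_0^q=X^q. \]

\begin{lem}\label{lem:R}
Every element of $\Omega[[X]]$ which is separable algebraic over $F$ lies in $R$. Every $v\in\cD$ extends to a derivation $R\to\Omega[[X]]$, and $v(\varpi)\in\Omega$.
\end{lem}

\begin{proof}
The ring $R\otimes_{K^s}\Omega$ is the henselisation of the local ring of $C_\Omega$ at $c$. Its fraction field is therefore separably closed in its completion $\Omega((X))$. This fraction field is purely inseparable over that of $R$, and the first statement follows.

The derivation $v$ maps $K^s\otimes_k\mathcal O(U)$ into $\Omega[[X]]$. As $R$ is ind-\'etale over this ring, $v$ extends to a derivation $R\to\Omega[[X]]$. Finally, $v(\varpi)=-v(x_0^q)\in\Omega$.
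\end{proof}

\begin{cor}\label{cor:unramified}
If $\pi$ is unramified above $c$, then $\nu(v)$ is regular at $c$ for every $v\in\cD$.
\end{cor}

\begin{proof}
The coordinates of $y$ lie in $\Omega[[X]]$, and hence in $R$.
\end{proof}

\noindent We call $c$ a \emph{reflection point} if the image of $\rho_c$ is generated by a reflection. At such a point $\art_c=1$.

\begin{lem}\label{lem:reflection}
At a reflection point $c$, one of the following holds.
\begin{enumerate}
\item For every $v\in\cD$, the section $\nu(v)$ is regular at $c$.
\item The point $c$ is not in $C(k)$, and there are a linear form $\lambda_c\colon\cD\to\Omega$ and a unit $u_c\in\Omega[[X]]^\times$ such that
\[ \langle\nu(v),\nu(v')\rangle\equiv\lambda_c(v)\lambda_c(v')\,u_cX^{-q}\pmod{\Omega[[X]]} \]
for all $v,v'\in\cD$. Moreover, $\nu(v)$ is regular at $c$ whenever $\lambda_c(v)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
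Decompose $\ft=\ft^+\oplus k\varepsilon$ into the $(+1)$- and $(-1)$-eigenspaces of the reflection. The summands are orthogonal, so $\langle\varepsilon,\varepsilon\rangle\neq0$. Write $y=y^++\beta\varepsilon$. The completed local ring of $Y$ is $\Omega[[t]]$ with $t^2=X$. Since $y$ is invariant, the coordinates of $y^+$ lie in $\Omega[[X]]$ and $\beta\in t\,\Omega[[X]]$. We have $\beta\neq0$ because $y$ has trivial stabiliser.

By Lemma~\ref{lem:R}, the coordinates of $y^+$ and the element $\beta^2$ lie in $R$. Write $\beta^2=u\varpi^m$ with $u\in R^\times$ and $m\geq1$. Then
\begin{equation}\label{eq:nu}
\nu(v)=v(y^+)+\frac\beta2\left(\frac{v(u)}{u}+m\frac{v(\varpi)}{\varpi}\right)\varepsilon.
\end{equation}
The terms $v(y^+)$ and $v(u)/u$ are regular. If $m\geq2$, then $(\beta/\varpi)^2=u\varpi^{m-2}$ is regular, and (1) holds. If $c\in C(k)$, then $v(\varpi)=0$ for all $v$, and (1) holds again.

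Otherwise $m=1$ and $c\notin C(k)$. Put $\lambda_c(v)=v(\varpi)$. When we pair two expressions \eqref{eq:nu}, the only term which can have a pole is
\[ \frac{\langle\varepsilon,\varepsilon\rangle}{4}\cdot\frac{\beta^2}{\varpi^2}\,v(\varpi)v'(\varpi). \]
This gives (2) with $u_c=\langle\varepsilon,\varepsilon\rangle u/4$.
\end{proof}

\subsection{The remaining branch points}
At the other branch points we do not compute the polar part of $\nu(v)$. Instead we show that it vanishes whenever $v$ kills a field of definition of the local cover.

\begin{prop}\label{prop:other}
Let $c$ be a branch point which is not a reflection point. Then the subspace
\[ \cD_c=\{v\in\cD:\nu(v)\text{ is regular at }c\} \]
has codimension at most $\frac12\art_c$ in $\cD$.
\end{prop}

\begin{proof}
Take the field given by Proposition~\ref{prop:descent} for $\rho_c$, adjoin $x_0$, and let $\Omega_0$ be the algebraic closure. Then $c\in C(\Omega_0)$ and $\rho_c$ descends to $\Omega_0$. By Proposition~\ref{prop:conductor},
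\[ \trdeg(\Omega_0/k)\leq1+\mu(\rho_c)\leq\tfrac12\art_c. \]
The completion of $\Omega(Y)$ above $c$ has the form $\Omega((t))$, where $\Omega_0((t))$ is a finite extension of $\Omega_0((X))$. In particular, $k(C)\subset\Omega_0((t))$.

Let $K_1$ be the separable closure of the compositum $K\Omega_0$ in $\Omega$. Then $F\subset K_1((t))$, and $\Omega$ is purely inseparable over $K_1$. The field $\bigcup_iK_1^{1/p^i}((t))$ is henselian and dense in $\Omega((t))$, so it is separably closed in $\Omega((t))$. It is also purely inseparable over $K_1((t))$. The coordinates of $y$ are regular and separable over $F$, so they lie in $K_1[[t]]$.

Let $v\in\Der_{\Omega_0}(K_1,K_1)$, and let it act on $K_1((t))$ through the coefficients. This derivation vanishes on $k(C)$ and agrees with $v$ on $K$. By the uniqueness of extensions, it sends $y$ to $\nu(v|_K)$. It also preserves $K_1[[t]]$, so $v|_K\in\cD_c$.

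The restriction map $\Der_{\Omega_0}(K_1,K_1)\to\Der_k(K,K_1)$ is injective, and $\cD=\Der_k(K,K_1)\otimes_{K_1}\Omega$. Therefore
\[ \dim_\Omega\cD_c\geq\dim_{K_1}\Der_{\Omega_0}(K_1,K_1)\geq\trdeg(K_1/\Omega_0)=\dim Z-\trdeg(\Omega_0/k).\qedhere \]
\end{proof}

\section{The dimension estimate}\label{sec:estimate}

\subsection{Choosing the residue pairing}
We keep the notation of Section~\ref{sec:derivatives}. Let $\Sigma$ be the set of reflection points at which Lemma~\ref{lem:reflection}(1) fails, and set
\[ \mathcal M=L^2\otimes\omega^{-1},\qquad\deg\mathcal M=2(d-g+1). \]
Dividing a rational section of $L^2$ by a non-zero section $\theta$ of $\mathcal M$ gives a rational differential form. For $c\in\Sigma$ with $\theta(c)\neq0$, we define
\[ \kappa_c(\theta)=\Res_c\left(u_cX^{-q}\,\frac{e^2}{\theta}\right), \]
where $X$, $q$ and $e$ are the local data at $c$. If $q=1$, this residue is automatically non-zero. If $q>1$, it depends on the $(q-1)$-jet of $\theta$, and we must choose $\theta$ with some care.

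\begin{lem}\label{lem:theta}
There is a non-zero $\theta\in H^0(C_\Omega,\mathcal M)$ which vanishes at no branch point of $\pi$ and satisfies $\kappa_c(\theta)\neq0$ for all $c\in\Sigma$.
\end{lem}

\begin{proof}
Either $\mathcal M=\omega$ and $g\geq2$, or $\deg\mathcal M\geq\max(2g,2)$. In both cases $\mathcal M$ is base point free of positive degree, and $h^0(\mathcal M)\geq\frac12\deg\mathcal M+1$.

We first find $\theta_0,\theta_1\in H^0(C,\mathcal M)$ such that $\psi=\theta_1/\theta_0$ has $d\psi\neq0$. If there were none, the morphism defined by $\mathcal M$ would factor through Frobenius. All sections of $\mathcal M$ would then be pulled back from a line bundle of degree $\frac1p\deg\mathcal M$. This would give $h^0(\mathcal M)\leq\frac1p\deg\mathcal M+1$, a contradiction.

The lemma imposes finitely many open conditions on $\theta$, so it suffices to satisfy each one separately. Base point freeness deals with the non-vanishing at a branch point. Let $c\in\Sigma$. Since $c\notin C(k)$, it lies over the generic point of $C$. Hence $\theta_0(c)\neq0$, and $w=\psi-\psi(c)$ is a uniformiser at $c$. For $\tau\in\Omega$, consider the global section $\theta=\theta_0(1-\tau w)$. We have
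\[ \kappa_c(\theta)=\sum_{i=0}^{q-1}\tau^i\Res_c\left(w^iu_cX^{-q}\,\frac{e^2}{\theta_0}\right). \]
The coefficient of $\tau^{q-1}$ is the residue of a form with a pole of order exactly one. This polynomial in $\tau$ is therefore non-zero.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $Z\subset\cA^\heartsuit$ be an irreducible closed subset with geometric generic point $a$, and let $H=H_a$. Then
\[ \dim Z\leq\begin{cases}\dim\Prym_a&\text{if }L=\omega,\\ \dim\Prym_a+r(d-2g+2)-r_H&\text{if }d>2g-2.\end{cases} \]
In both cases $\codim Z\geq\delta(a)$.
\end{thm}

\begin{proof}
Let $B$ be the set of branch points which are not reflection points, and put $\cD'=\bigcap_{c\in B}\cD_c\subset\cD$. By Proposition~\ref{prop:other},
\begin{equation}\label{eq:step1}
\dim Z\leq\dim\cD'+\frac12\sum_{c\in B}\art_c.
\end{equation}
By Corollary~\ref{cor:unramified} and Lemma~\ref{lem:reflection}, the section $\nu(v)$ is regular outside $\Sigma$ for every $v\in\cD'$.

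Choose $\theta$ as in Lemma~\ref{lem:theta}. If $c$ is a zero of $\theta$ of order $n_c$, then $\pi$ is unramified above $c$. The space
\[ V_c=\ft\otimes_k\Omega[[X]]/(X^{n_c}) \]
carries the non-degenerate symmetric form $(\xi,\xi')\mapsto\Res_c(\langle\xi,\xi'\rangle e^2/\theta)$. For $c\in\Sigma$, let $V_c=\Omega$ with the form $(\xi,\xi')\mapsto\kappa_c(\theta)\xi\xi'$, which is non-degenerate by the choice of $\theta$. Let $V$ be the orthogonal direct sum of all these spaces. It is non-degenerate of dimension $2r(d-g+1)+\#\Sigma$.

Define a linear map $\phi\colon\cD'\to V$ as follows. At a zero of $\theta$, the component of $\phi(v)$ is the expansion of $\nu(v)$ modulo $X^{n_c}$. At $c\in\Sigma$, it is $\lambda_c(v)$. For $v,v'\in\cD'$, the rational differential form
\[ \frac{\langle\nu(v),\nu(v')\rangle}{\theta} \]
on $C_\Omega$ has poles only on $\Sigma$ and at the zeros of $\theta$. By Lemma~\ref{lem:reflection}(2), the sum of its residues is the pairing of $\phi(v)$ with $\phi(v')$ in $V$. The residue theorem shows that the image of $\phi$ is totally isotropic. Hence
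\begin{equation}\label{eq:step2}
\dim\cD'\leq\dim\ker\phi+r(d-g+1)+\tfrac12\#\Sigma.
\end{equation}

Let $v\in\ker\phi$. Then $\nu(v)$ is regular everywhere and is divisible by $\theta$, so
\[ \nu(v)/\theta\in H^0\bigl(Y,\ft\otimes\pi^*(\omega\otimes L^{-1})\bigr)^H. \]
If $d>2g-2$, this space is zero. If $L=\omega$, it is $\ft^H\otimes\Omega$, which has dimension at most $r_H$ by Lemma~\ref{lem:weyl}(3). Since $\nu$ is injective by Lemma~\ref{lem:nu}, the same bounds hold for $\ker\phi$.

We have $\art_c=1$ for $c\in\Sigma$. Combining \eqref{eq:step1} and \eqref{eq:step2}, we obtain
\[ \dim Z\leq r(d-g+1)+\frac12\sum_c\art_c+\begin{cases}r_H&\text{if }L=\omega,\\0&\text{if }d>2g-2.\end{cases} \]
By Lemma~\ref{lem:delta}, this is the stated bound on $\dim Z$. Subtracting it from \eqref{eq:dimA} gives $\codim Z\geq\delta(a)$ if $L=\omega$. If $d>2g-2$, it gives $\codim Z\geq\delta(a)+r_H-r_W\geq\delta(a)$.
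\end{proof}

\begin{cor}\label{cor:severi}
Let $G=\GL_n$. Let $Z\subset\cA$ be an irreducible subvariety whose geometric generic spectral curve is integral, generically \'etale over $C$, and of geometric genus $\gamma$. Then $\dim Z\leq\gamma$ if $L=\omega$, and $\dim Z\leq\gamma-1+n(d-2g+2)$ if $d>2g-2$.
\end{cor}

\begin{proof}
The geometric generic point $a$ lies in $\cA^\heartsuit$, and $H\subset S_n$ is transitive. Thus $r_H=1$ and $\Lambda=\ZZ[H/H_1]$, where $H_1$ is the stabiliser of a letter. The normalisation of the spectral curve is $Y/H_1$, so $\dim\Prym_a=\gamma$. Now apply Theorem~\ref{thm:main} to the closure in $\cA^\heartsuit$ of the generic point of $Z$.
\end{proof}

\subsection{Examples}\label{sec:examples}
We first show that the case $q>1$ of Lemma~\ref{lem:reflection} occurs. Take $C=\mathbb P^1$, $G=\SL_2$ and $d=(p+1)/2$, and consider the family $y^2=x^p-s$ with parameter $s$. The point $x=s^{1/p}$ is a reflection point with $q=p$. The normalisation is given by $x=s^{1/p}+t^2$ and $y=t^p$. For $v=\partial/\partial s$ we find
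\[ \nu(v)\,dx=-\frac{dx}{2y}=-t^{1-p}\,dt. \]
This form has a pole of order $p-1$ at $t=0$. In characteristic zero, the corresponding form for an equigeneric family would be regular there.

Next, the hypothesis of generic \'etaleness in Corollary~\ref{cor:severi} is necessary. Take $n=p$, $g\geq2$ and $L=\omega$. Consider the spectral curves $y^p=b$, where $b\in H^0(C,\omega^p)$ is not a $p$-th power. They are integral with function field $k(C)^{1/p}$, so they have geometric genus $g$. However, they form a family of dimension $(2p-1)(g-1)>g$.

Finally, let $\rho$ be the permutation representation of a separable extension of $\Omega((X))$ of degree $p$. Its image is $\ZZ/p\ZZ\rtimes\ZZ/m\ZZ$ with $m\mid p-1$. If $u$ is the positive upper jump, then
\[ \art(\rho)=(p-1)(u+1),\qquad\mu(\rho)=\lceil u\rceil. \]
The inequality of Proposition~\ref{prop:conductor} therefore fails for $p=3$ and $u=1/2$, and for $p=2$ and every $u$. We do not know whether Theorem~\ref{thm:main} holds for $\GL_n$ in these two characteristics.

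\end{document}
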